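# Exact tests without identification

Claude

*Autonomous unpublished manuscript*

**Abstract.** When nuisance parameters may be weakly identified, can a test have null rejection probability exactly α and still detect departures of order n^{-1/2}? We give a necessary and sufficient condition. For every algebraic hypothesis on a Gaussian mean, whatever its singularities, we construct an exactly uniform p-value. Its type II error is at most of order exp(−cd²), where d is the distance from the mean to the *complex* zero set of the hypothesis. No similar test can improve on this, apart from the constants. We deduce uniformly asymptotically similar, rate-optimal subvector tests for heteroskedastic linear IV models, efficient under strong identification. In the limit experiment of weakly identified nonlinear GMM, by contrast, all similar specification and subvector tests are trivial. For nonlinear regression we determine exactly which local departures an asymptotically similar specification test can detect at a point of non-identification.

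## 1. Introduction

### 1.1 The question and previous results

Hill (2021) tests the specification of the regression

$$y=\zeta'x+\beta'g(x,\pi)+\epsilon, \tag{1}$$

in which π is unidentified when β = 0. The null law of his statistic depends on parameters that cannot be consistently estimated. Following Andrews and Cheng (2012), he maximizes a p-value over them, which aims only at an upper bound on the rejection probability. He also argues that the usual supremum, average and integrated moment statistics cannot be consistently bootstrapped.

The underlying question is whether this conservativeness is necessary. A test is *similar* if its rejection probability equals α at every null point. A p-value is *exact* if it is uniform at every null point. Exactness alone is easy, since one can ignore the data. We ask for exactness together with power against departures of order n^{-1/2}.

The best previous results that I know of are as follows.

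- **Tests of the full parameter.** Powerful similar tests are obtained by conditioning (Moreira 2003; Andrews and Mikusheva 2016a).
- **Subvector and specification tests with weakly identified nuisance parameters.** General methods bound the size. See Andrews and Mikusheva (2016b), D. Andrews (2017), Guggenberger, Kleibergen and Mavroeidis (2019, 2021), Inoue, Jordà and Kuersteiner (2025), and Antoine and Lavergne (2026). Ren (2026) notes that similarity rarely holds here, and obtains it in a special model.
- **Singular polynomial hypotheses.** Exact tests are known for special cases such as μ₁μ₂ = 0 with independent estimates (van Garderen and van Giersbergen 2021; Miles and Chambaz 2021). Sturma, Drton and Leung (2022) give asymptotically valid tests for general polynomial constraints. They estimate each constraint to accuracy n^{-1/2}, which at a quadratic singularity corresponds to distance n^{-1/4}. Bei and Navjeevan (2026) show that similar tests have low power close to degenerate points.
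- **Existence of similar tests.** Wijsman (1958) generates similar tests under polynomial constraints with a differential operator. Linnik (1968) and Palamodov (1967) developed the analytic theory. I know of no general power guarantee in that literature.

### 1.2 The main theorem

Let Y ~ N(μ, I_k). Any known nonsingular covariance reduces to this case. For an algebraic set V ⊂ ℂ^k, let deg V be the sum of the degrees of its irreducible components, and put

$$d(\mu)=\inf_{z\in V}|z-\mu| .$$

A *cone* is a nonempty set closed under multiplication by positive scalars. Throughout, 0 < α < 1.

**Theorem 1.**

(a) Let V ⊊ ℂ^k be an algebraic set of degree at most D that contains a real point. There is a Borel function p: ℝ^k → [0,1] such that p(Y) is exactly uniform for every μ ∈ V ∩ ℝ^k, and

$$\mathbb P_\mu\{p(Y)>\alpha\}\le C\alpha^{-1}e^{-c\,d(\mu)^2}\qquad\text{for all }\mu\in\mathbb R^k\text{ and all }\alpha. \tag{2}$$

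The constants c, C > 0 depend only on k and D.

(b) Let M ⊂ ℝ^k be a nonempty semialgebraic set or a cone, and let V be its Zariski closure in ℂ^k. Every test φ with 𝔼_μφ = α on M has power α on V ∩ ℝ^k, and satisfies

$$1-\mathbb E_\mu\varphi\ge(1-\alpha)^2e^{-d(\mu)^2}\qquad\text{for all }\mu\in\mathbb R^k. \tag{3}$$

For M as in (b), this gives the following criterion.

> A similar test whose power tends to one as dist(μ, M) → ∞ exists if and only if d(μ) → ∞ as dist(μ, M) → ∞.

Three kinds of behaviour occur.

1. **Exactness costs nothing in rate.** This holds for finite unions of proper linear subspaces. It also holds for hypotheses "rank ≤ r" with any nonsingular covariance, since the real and complex distances are comparable by the Eckart–Young theorem.
2. **Exactness changes the rate.** Observe N(θ, I₂/n) and test θ₂² = θ₁³. The point (−t, 0) has real distance t from the null, but is within t^{3/2} of the complex zero (−t, it^{3/2}). By (3), no similar test detects it consistently unless t ≫ n^{-1/3}.
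3. **Exactness destroys all power.** Let M consist of the vectors b(e^{πx₁}, …, e^{πx_k}), with b real, π in an interval, and the x_i rationally independent. Distinct monomials give distinct exponentials in π, so V = ℂ^k.

### 1.3 Uniform asymptotics and efficiency

Let M ⊂ M₁ ⊂ ℝ^k be nonempty closed sets, the null and the maintained model. Assume M lies in an algebraic set V ⊊ ℂ^k.

Consider a class of data laws with parameters θ ∈ M₁ and Σ, where the eigenvalues of Σ lie in [1/K, K]. Assume that, uniformly over the class, the law of $(\sqrt n(\hat\theta-\theta),\hat\Sigma)$ is within Prokhorov distance r_n of N(0,Σ) ⊗ δ_Σ. Here r_n is a given positive sequence tending to zero. Write $\bar F_r$ for the χ²_r survival function, and put

$$LR_n=\min_{\vartheta\in M}Q_n(\vartheta)-\min_{\vartheta\in M_1}Q_n(\vartheta),\qquad Q_n(\vartheta)=n(\hat\theta-\vartheta)'\hat\Sigma^{-1}(\hat\theta-\vartheta).$$

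**Theorem 2.** There are randomized p-values p_n with the following properties.

(i) sup_u |ℙ(p_n ≤ u) − u| → 0, uniformly over all laws with θ ∈ M.

(ii) ℙ(p_n > α) ≤ Cα^{-1} exp(−cn dist(θ,V)²) + o(1), uniformly over the class.

(iii) Suppose M and M₁ are C² manifolds near θ₀ ∈ M, with dimensions differing by r ≥ 1. If θ = θ₀ + O(n^{-1/2}), then $p_n=\bar F_r(LR_n)+o_{\mathbb P}(1)$.

**Corollary 3 (subvector IV).** Let y = X′β + W′γ + u with 𝔼[Zu] = 0, dim Z ≥ dim X + dim W, and i.i.d. data. Suppose the entries of Z(y − X′β₀, W′, X′) have fourth moments at most K and joint covariance at least I/K. Instrument strength and heteroskedasticity are otherwise unrestricted.

Then there is a uniformly asymptotically similar test of β = β₀ that is equivalent to the efficient GMM test under strong identification. Its type II error is at most Cα^{-1}exp(−cns²) + o(1), where s is the smallest singular value of 𝔼[Z(y − X′β₀, W′)].

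The number s is the distance from the reduced form to the null set. So the separation rate n^{-1/2} is the best possible.

### 1.4 Omnibus specification tests

Let H be a separable real Hilbert space. A *form* is a function P(h) = ⟨B, h^{⊗j}⟩, where j ≥ 1 and the kernel B is a symmetric element of the Hilbert tensor power H^{⊗j}. The *hull* $\hat F$ of a cone F ⊂ H is the common zero set of all forms that vanish on F. It is a closed cone containing F.

Now let (x_i, y_i) be i.i.d., with x in a unit cube, and let H be L² of that cube. Let 𝒫 be the class of laws ν for which x has a density in [1/K, K], Var(y|x) ≥ 1/K and 𝔼[y⁴|x] ≤ K. Write m_ν for the regression function.

The null is m_ν ∈ F. Here F is a cone that contains a finite-dimensional space L of bounded functions, and F + L = F. In (1), L is the linear part, where identification fails.

**Theorem 4.**

(a) Take Gaussian errors, with a fixed design density and a fixed variance function, both bounded away from 0 and ∞. Let β_n(h) be the rejection probability of any sequence of tests when m = h/√n. If β_n(f) → α for every f ∈ F, then β_n(h) → α for every $h\in\hat F$.

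(b) Suppose {f ∈ F: ‖f‖ ≤ 1} is relatively compact. Let p°_n be any p-values that are valid away from weak identification. That is, for every t_n → ∞, they are asymptotically uniform, uniformly over null laws with √n dist(m_ν, L) ≥ t_n. Then there are randomized p-values p_n such that:

(i) sup_u |ℙ(p_n ≤ u) − u| → 0, uniformly over **all** null laws in 𝒫;

(ii) ℙ(p_n = p°_n) → 1 under every fixed ν ∈ 𝒫 with m_ν ∉ L;

(iii) if $h\notin\hat F$, and ν_{n,t} ∈ 𝒫 has regression function in L + th/√n, then
$$\lim_{t\to\infty}\liminf_{n\to\infty}\mathbb P_{\nu_{n,t}}(p_n\le\alpha)=1 .$$

Thus the hull is exactly the set of directions that asymptotically similar tests cannot detect. One test detects all the others.

The compactness condition holds in (1) if π ranges over a compact set, π ↦ g(·,π) is L²-continuous, and the components of x and g(·,π) are linearly independent for each π. The intended p°_n is a classical wild-bootstrap p-value, whose validity in the identified regime is an input. An independent uniform variable always qualifies, so (i) and (iii) do not depend on that input.

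Section 6 computes three hulls. For the regression function in Hill's simulations, the hull is an explicit three-parameter family. For another analytic regression model, and for weakly identified nonlinear GMM, it is the whole space.

## 2. An exact pivot for one polynomial

The construction adds *imaginary* noise to Y. Wijsman's operator then contains only antiholomorphic derivatives, so it commutes with division by the polynomial. This lets us start from a powerful statistic and make it exact by a small relative change in its density.

Let P be a complex polynomial on ℂ^k of degree D ≥ 1. Write ∇^jP for the array of its j-th holomorphic derivatives, indexed by ordered j-tuples, and ‖·‖ for the Euclidean norm of an array. Define

$$\delta_P(w)=\min_{1\le j\le D}\left(\frac{|P(w)|}{\|\nabla^jP(w)\|}\right)^{1/j},$$

with δ_P = 0 where P = 0. Note that ‖∇^DP‖ is a positive constant.

**Proposition 5.** There is a randomized p-value p such that, for all μ ∈ ℝ^k and all α,

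$$\sup_u|\mathbb P_\mu(p\le u)-u|\le\frac{|P(\mu)|}{\|\nabla^DP\|}, \tag{4}$$

$$\mathbb P_\mu(p>\alpha)\le C\alpha^{-1}e^{-c\,\delta_P(\mu)^2}. \tag{5}$$

The constants depend only on D, and not on k.

**Construction.** Put u_j = ‖∇^jP‖² and m = D!. Define

$$\Delta=\Big(\sum_{j=1}^D(u_j/u_0)^{m/j}\Big)^{-1/(2m)},$$

with Δ = 0 where P = 0. Then δ_P/2 ≤ Δ ≤ δ_P. The function Δ is continuous, and it is smooth where P ≠ 0.

Fix a smooth σ ≥ 0 with σ(s) = 0 for s ≤ 1 and σ(s) = s² for s ≥ 2. Let ρ = εσ(Δ), where ε = ε(D) ∈ (0,1] is chosen below. Let Λ(t) = 1/(1+e^{-t}) and λ = Λ′.

For w = x + iξ, write $\bar\partial_a=(\partial_{x_a}+i\partial_{\xi_a})/2$, and let $\bar\nabla^j$ be the array of j-th derivatives of this type. Set

$$q(t\mid w)=\lambda(t-\rho(w))+\operatorname{Re}\sum_{j=1}^D\frac{(-2)^j}{j!}\,\frac{\nabla^jP(w)}{P(w)}\cdot\bar\nabla^j\big[\lambda(t-\rho(w))\big]. \tag{6}$$

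The dot is the bilinear contraction, and the sum is zero where Δ < 1.

Draw Z ~ N(0, I_k) independently of Y and put W = Y + iZ. Draw T from q(·|W), and let p = 1 − Λ(T).

**Proof.** Constants below depend only on D.

*Step 1: q is a density.* We claim that, where P ≠ 0,

$$\|\bar\nabla^r\Delta\|\le C\Delta^{1-r},\qquad 1\le r\le D. \tag{7}$$

Fix w and let s = Δ(w). Replacing P by v ↦ P(w+sv)/P(w) replaces Δ by v ↦ Δ(w+sv)/s. It is therefore enough to prove (7) at a point where u₀ = 1 and Δ = 1.

At such a point, (u₀,…,u_D) lies in the compact set {u₀ = 1, u_j ≥ 0, Σ_{j≥1} u_j^{m/j} = 1}. Near this set, Δ is a fixed smooth function of (u₀,…,u_D). Since P is holomorphic, $\bar\nabla^ru_j$ is a contraction of ∇^jP with the conjugate of ∇^{j+r}P. Hence

$$\|\bar\nabla^ru_j\|\le(u_ju_{j+r})^{1/2}\le1 .$$

The chain rule writes $\bar\nabla^r\Delta$ as a sum of boundedly many tensor products of these arrays, with bounded coefficients. The Euclidean norm is multiplicative on tensor products, so (7) follows.

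Where Δ ≥ 1, (7) gives $\|\bar\nabla^r\rho\|\le C\varepsilon\Delta^r$. The logistic density satisfies |λ^{(r)}| ≤ C_rλ. A second use of the chain rule gives

$$\|\bar\nabla^j[\lambda(t-\rho)]\|\le C\varepsilon\Delta^j\lambda(t-\rho),\qquad 1\le j\le D.$$

Also ‖∇^jP‖/|P| ≤ Δ^{-j}. For small enough ε(D), therefore,

$$\tfrac12\lambda(t-\rho(w))\le q(t\mid w)\le\tfrac32\lambda(t-\rho(w)). \tag{8}$$

The sum in (6) is a linear combination of the functions λ^{(r)}(t−ρ), r ≥ 1, with coefficients free of t. It integrates to zero in t, so q is a probability density.

*Step 2: exactness.* Let G be smooth, with all derivatives of polynomial growth. Gaussian integration by parts in x_a and ξ_a gives

$$\mathbb E_\mu\big[((w_a-2\bar\partial_a)G)(W)\big]=\mu_a\,\mathbb E_\mu G(W).$$

Multiplication by w_b commutes with $\bar\partial_a$. Iterating the identity and using Taylor's formula, we get

$$\mathbb E_\mu\sum_{j=0}^D\frac{(-2)^j}{j!}\nabla^jP(W)\cdot\bar\nabla^jG(W)=P(\mu)\,\mathbb E_\mu G(W). \tag{9}$$

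Take G_t = {λ(t−ρ) − λ(t)}/P, extended by zero near the zeros of P. It is supported in {Δ ≥ 1}. On that set |P| ≥ ‖∇^DP‖ and Δ ≤ (u₀/u_D)^{1/(2D)}, so the growth condition holds.

Since 1/P is holomorphic off the zeros of P, the real part of the sum in (9) equals q(t|W) − λ(t). Thus T has density

$$\lambda(t)+\operatorname{Re}\{P(\mu)\,\mathbb E_\mu G_t(W)\}.$$

Integrate over a half-line. We have |Λ(t−ρ) − Λ(t)| ≤ 1, and |P| ≥ ‖∇^DP‖ wherever ρ ≠ 0. This gives (4).

*Step 3: power.* The event p > α means e^T < (1−α)/α. By (8) and the bound Λ(t) ≤ e^t,

$$\mathbb P_\mu(p>\alpha)\le\tfrac32\alpha^{-1}\,\mathbb E_\mu e^{-\rho(W)}. \tag{10}$$

Let δ = δ_P(μ). By enlarging C we may assume δ ≥ 20. Multiplying P by a constant, we may assume P(μ) = 1.

Put N = W − μ. For a symmetric array A of order r, Wick's formula gives

$$\mathbb E|A[N^{\otimes r}]|^2=2^rr!\,\|A\|^2. \tag{11}$$

For 0 ≤ j ≤ D,

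$$\delta^j\{\nabla^jP(W)-\nabla^jP(\mu)\}=\sum_{r\ge1}\frac{\delta^j}{r!}\nabla^{j+r}P(\mu)[N^{\otimes r}]. \tag{12}$$

By (11), the r-th term has L² norm at most (√2/δ)^r.

Gaussian hypercontractivity states that a polynomial X of degree r in Gaussian variables satisfies ‖X‖_{L^b} ≤ (b−1)^{r/2}‖X‖_{L²} for b ≥ 2 (Janson 1997, Theorem 5.10). The vector-valued version follows from Minkowski's inequality. Take b = δ²/200. Then (12) has L^b norm at most Σ_{r≥1} 10^{-r} = 1/9.

By Markov's inequality, outside an event of probability at most (D+1)e^{-b}, all the arrays (12) have norm at most 1/2. In that case |P(W)| ≥ 1/2 and ‖∇^jP(W)‖ ≤ (3/2)δ^{-j}. Hence Δ(W) ≥ δ/6 ≥ 2 and ρ(W) ≥ εδ²/36. With (10), this proves (5). ∎

## 3. Proof of Theorem 1

### 3.1 Two geometric lemmas

The first lemma is a version of Hörmander (1983, Lemma 11.1.4).

**Lemma 6.** If P has degree between 1 and D, and has no zero in the complex ball B(μ,s), then δ_P(μ) ≥ s/(D√k).

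**Proof.** For a unit vector v, write P(μ+tv) = P(μ)∏(1 − t/t_i), where |t_i| ≥ s. Then |∇^jP(μ)[v^{⊗j}]| ≤ (D/s)^j|P(μ)|. Now apply (11), together with

$$\mathbb E|N|^{2j}=2^jk(k+1)\cdots(k+j-1)\le2^jj!\,k^j. \qquad∎$$

We use two standard facts about irreducible complex varieties (Mumford 1976; Heintz 1983).

- The closure of the image under an affine or projective linear projection is irreducible, with no larger dimension or degree. The Euclidean and Zariski closures of this image agree.
- A proper subvariety of degree at most D lies in a hypersurface of degree at most D.

**Lemma 7.** Let V ⊊ ℂ^k be a nonempty algebraic set of degree at most D, and let w ∉ V. Some polynomial of degree at most D vanishes on V and has no zero in B(w, c₀ dist(w,V)), where c₀ = (3D)^{-k}.

**Proof.** By taking products over components, we may assume V is irreducible. Take w = 0 and use induction on k. If V is a hypersurface, as it must be for k = 1, use its equation.

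Otherwise dim V ≤ k − 2. The image of V in projective (k−1)-space then lies in a hypersurface of degree at most D. So a nonzero homogeneous polynomial Q of degree at most D vanishes on V.

Normalize Q so that its maximum modulus on the unit sphere is 1, attained at v. Cauchy's estimate on discs of radius 1/D gives |∇Q| ≤ D(1+1/D)^D ≤ 3D on the unit ball. Every zero of Q in that ball is thus at least 1/(3D) away from v.

For z ∈ V, the projection of v onto ℂz is such a zero. So the sine of the angle between ℂz and ℂv is at least 1/(3D). Consequently the projection of z onto v^⊥ has norm at least |z|/(3D).

The closure V′ of the projection of V is therefore a proper irreducible subvariety of v^⊥, of degree at most D, with dist(0,V′) ≥ dist(0,V)/(3D). Apply the induction hypothesis to V′ and compose with the projection. ∎

### 3.2 A randomized p-value

We use Gaussian data splitting (see, for example, Leiner et al.). If Z′ ~ N(0,I) is independent of Y, then Y + Z′ is independent of

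$$Y'=(Y-Z')/\sqrt2\sim N(\mu/\sqrt2,\,I).$$

Round Y + Z′ to a point w ∈ ℤ^k. Let P_w be the polynomial from Lemma 7. If w ∈ V, use any nonzero polynomial of degree at most D that vanishes on V. Apply Proposition 5 to Y′ and the polynomial z ↦ P_w(√2 z).

By (4), the resulting p-value is exact on V ∩ ℝ^k, conditionally on w.

Let d = d(μ) > 0. Except with probability Ce^{-cd²}, we have |w − μ| ≤ c₀d/4. In that case P_w has no zero in B(μ, c₀d/2). Lemma 6 and (5) now give (2).

### 3.3 Removing the randomization

We add rapid oscillations that leave every null law unchanged. They come from Wijsman's operator. The iteration is modelled on convex integration (De Lellis and Székelyhidi 2009).

Translate so that 0 ∈ V. Then |μ| ≥ d(μ). Norms and inner products in this subsection are those of L²(N(0,I_k)).

Let f₀(u|y) be the conditional density, given Y = y, of the p-value from §3.2. It is positive and continuous on (0,1) × ℝ^k. Indeed, the conditional density of T is a Gaussian average of the positive, continuous and uniformly bounded functions (6). Continuity follows by dominated convergence, using y + Z′ as the integration variable.

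Fix a nonconstant polynomial P vanishing on V, with leading homogeneous part P_top. Choose a real ξ with P_top(ξ) ≠ 0. For a real a ∈ C_c^∞((0,1) × ℝ^k) with ∫a du = 0, define

$$\psi_\omega=\frac{a(u,y)\,e^{i\omega\xi\cdot y}}{P_{\rm top}(-i\omega\xi)},\qquad r_\omega=\operatorname{Re}\,P(y-\partial_y)\psi_\omega .$$

The operators y_b − ∂_b commute with each other. Integration by parts gives 𝔼_μ r_ω(u,Y) = Re{P(μ)𝔼_μψ_ω(u,Y)}. Hence, as ω → ∞:

- r_ω = a cos(ωξ·y) + O(1/ω) uniformly;
- r_ω is supported in the support of a, and ∫r_ω du = 0;
- 𝔼_μ r_ω(u,Y) = 0 for real μ ∈ V;
- |𝔼_μ r_ω(u,Y)| ≤ C_a ω^{-1}e^{-|μ|²/4} for all u and μ.

Suppose f_n is a positive continuous conditional density, with conditional mean m_n(y) and variance v_n(y). We can choose a with |a| ≤ 3f_n/4 and with ∫ua du arbitrarily close in norm to v_n/2. To see this, take

$$\tfrac12\chi(u)\kappa(y)\,(u-m_\chi(y))\,f_n(u\mid y),$$

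where χ and κ are compactly supported cutoffs increasing to 1, and m_χ is the mean of the density proportional to χf_n. Then mollify.

Put f_{n+1} = f_n + r_ω and e_n = m_{n+1} − m_n. For large ω, f_{n+1} is a positive density. By the properties above and the Riemann–Lebesgue lemma, we can also arrange that

$$\|e_n\|^2\ge\frac{\|v_n\|^2}{16},\qquad |\langle e_n,m_j\rangle|\le2^{-n}\ \ (j\le n),\qquad |\mathbb E_\mu r_\omega|\le2^{-n}e^{-|\mu|^2/4}.$$

Now ‖m_{n+1}‖² = ‖m_n‖² + ‖e_n‖² + 2⟨e_n,m_n⟩ and ‖m_n‖ ≤ 1. So Σ‖e_n‖² < ∞, the norms ‖m_n‖ converge, and v_n → 0. For n > j,

$$\|m_n-m_j\|^2=\|m_n\|^2-\|m_j\|^2-2\langle m_n-m_j,m_j\rangle ,$$

which tends to zero as j → ∞. Thus m_n converges to a Borel function p with values in [0,1].

Draw U_n from f_n(·|Y). Then U_n − p(Y) → 0 in probability under μ = 0, and hence under every μ by absolute continuity. Each U_n is exactly uniform on V ∩ ℝ^k, so p(Y) is too.

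Under any μ, the laws of U_n and U₀ differ by at most 2e^{-|μ|²/4} in total variation. Therefore

$$\mathbb P_\mu\{p(Y)>\alpha\}\le\liminf_n\mathbb P_\mu(U_n>\alpha)\le\mathbb P_\mu(U_0>\alpha)+2e^{-d(\mu)^2/4}.$$

This proves (a).

### 3.4 The converse

The power function of φ extends to the entire function

$$\beta(z)=\mathbb E_0\big[\varphi(Y)\,e^{z\cdot Y-z\cdot z/2}\big].$$

We first show that β = α on V.

If M is a cone and μ ∈ M, then β(tμ) = α for all t > 0. Every homogeneous part of β − α therefore vanishes on M, and so on V.

If M is semialgebraic, it is a finite union of connected semialgebraic real-analytic manifolds M_i. The Zariski closure V_i of M_i is irreducible, of complex dimension dim M_i (Bochnak, Coste and Roy 1998, §§2.8, 2.9, 8.4). By Zariski density, M_i contains a regular point of V_i. Near that point, M_i is a totally real submanifold of V_i of maximal dimension. So β − α vanishes on an open subset of the regular locus of V_i. That locus is connected and dense, so β = α on V_i.

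Finally, take z ∈ V and put h = z − μ. By Cauchy–Schwarz and 0 ≤ φ ≤ 1,

$$1-\alpha=\Big|\mathbb E_\mu\big[(1-\varphi)\,e^{h\cdot(Y-\mu)-h\cdot h/2}\big]\Big|\le(1-\beta(\mu))^{1/2}e^{|h|^2/2}.$$

Minimizing over z gives (3). ∎

## 4. Proofs of Theorem 2 and Corollary 3

**Reduction to a Gaussian observation.** Let η = r_n^{1/2}, and put $\tilde\theta=\hat\theta+\eta Z_1/\sqrt n$ with Z₁ standard normal. Obtain $\tilde\Sigma$ from $\hat\Sigma$ by adding symmetric Gaussian noise of scale η and rounding the entries to multiples of η. Replace the result by I if its eigenvalues are not all in [1/(2K), 2K].

By Strassen's theorem, $(\sqrt n(\hat\theta-\theta),\hat\Sigma)$ can be coupled with its Gaussian approximation to within r_n, except with probability r_n. Once the noise is added, the two laws differ in total variation by at most r_n + Cr_n/η, which tends to zero.

In the approximating law, $\sqrt n(\tilde\theta-\theta)\sim N(0,\Sigma+\eta^2I)$ is independent of $\tilde\Sigma=\Sigma+o_{\mathbb P}(1)$. Up to a further uniformly vanishing error in total variation, we may therefore assume that, given $\tilde\Sigma$,

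$$Y=\sqrt n\,\tilde\Sigma^{-1/2}\tilde\theta\sim N(\mu,I),\qquad\mu=\sqrt n\,\tilde\Sigma^{-1/2}\theta .$$

Let M′, M₁′ and V′ be the images of M, M₁ and V under $\sqrt n\,\tilde\Sigma^{-1/2}$. Then deg V′ = deg V, and dist(μ,V′)² ≥ n dist(θ,V)²/(2K).

**The test.** Let R = log n and let Z₂ be a new standard normal vector. Round Y + √R Z₂ to w ∈ ℤ^k. This point is independent of

$$Y'=Y-Z_2/\sqrt R\sim N(\mu,\tau^2I),\qquad\tau^2=1+1/R.$$

Also |w − μ| ≤ R/4 with probability tending uniformly to one.

Call w *flat* if there are real affine subspaces A ⊊ A₁ with dist(w,A) ≤ R/2 such that, throughout B(w,R),

$$|\operatorname{dist}(\cdot,M')-\operatorname{dist}(\cdot,A)|\le1/R,\qquad|\operatorname{dist}(\cdot,M_1')-\operatorname{dist}(\cdot,A_1)|\le1/R .$$

If w is flat, fix such a pair and set

$$p_n=\bar F_{\dim A_1-\dim A}(S),\qquad S=\frac{\operatorname{dist}(Y',A)^2-\operatorname{dist}(Y',A_1)^2}{\tau^2}.$$

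Otherwise apply Theorem 1(a) to Y′/τ and V′/τ. The pair $(\tilde\Sigma,w)$ takes countably many values, so these choices are measurable.

**Parts (i) and (ii).** Condition on $(\tilde\Sigma,w)$, with |w − μ| ≤ R/4. Theorem 1 covers the non-flat case.

In the flat case, S is noncentral χ² with noncentrality

$$b^2=\{\operatorname{dist}(\mu,A)^2-\operatorname{dist}(\mu,A_1)^2\}/\tau^2 .$$

Under the null, b ≤ 1/R, which gives (i). In general μ ∈ M₁′, so b ≥ {dist(μ,V′) − 2/R}/τ. Moreover,

$$\mathbb P(p_n>\alpha)\le\alpha^{-1}\mathbb Ep_n\le C\alpha^{-1}\mathbb Ee^{-S/4}\le C\alpha^{-1}e^{-b^2/6}.$$

This gives (ii).

**Part (iii).** Consider the ball of radius 2R about the image of θ₀. On it, the distance functions of M′ and M₁′ differ from those of their nested tangent spaces by O(R²/√n). So w is flat with probability tending to one.

The selected A and A₁ have the same dimensions as these tangent spaces. To see this, take two affine subspaces of different dimensions, both within R/2 of w. The larger one contains a direction orthogonal to the smaller one. Moving along it shows that, for large R, their distance functions cannot agree to within 2/R on B(w,R).

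Finally, dist(Y′,A) = dist(Y,M′) + o_ℙ(1), and likewise for A₁. These distances are O_ℙ(1). Undoing the perturbations of $\hat\theta$ and $\hat\Sigma$ changes them by o_ℙ(1). Hence S = LR_n + o_ℙ(1). ∎

**Proof of Corollary 3.** Let θ = 𝔼[Z(y − X′β₀, W′, X′)], estimated by the sample mean, and let $\hat\Sigma$ be the sample covariance. The moment bounds give a uniform central limit theorem and law of large numbers, and hence a sequence r_n.

Let M₁ = {rank θ ≤ dim W + dim X}. Let M be the set on which the first 1 + dim W columns are linearly dependent, and let V be its complex analogue. By Eckart–Young, dist(θ,V) = dist(θ,M) = s.

At a strongly identified null point, M and M₁ are manifolds. Their codimensions are dim Z − dim W and dim Z − dim W − dim X. So r = dim X, and LR_n is the continuously updated GMM distance statistic. Apply Theorem 2. ∎

## 5. Proof of Theorem 4

### 5.1 Impossibility

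The Gaussian shift experiment on H has likelihood ratios exp{N(h) − ‖h‖²/2}, where N is an isonormal process under h = 0.

**Lemma 8.** In this experiment, a test with power α on a cone F has power α on $\hat F$.

**Proof.** The Wiener chaos expansion of the test φ gives

$$\mathbb E_h\varphi=\mathbb E_0\varphi+\sum_{j\ge1}\langle B_j,h^{\otimes j}\rangle,\qquad\sum_jj!\,\|B_j\|^2\le1 .$$

For f ∈ F, the entire function t ↦ 𝔼_{tf}φ equals α for t > 0. So 𝔼₀φ = α, and every form in the sum vanishes on F, hence on $\hat F$. ∎

For part (a), weight the norm of H by the design density divided by the variance function σ²(x). The weight is bounded away from 0 and ∞, so the class of forms is unchanged.

Under m = 0, the log likelihood ratio of h/√n is N_n(h) − ‖h‖²/2 + o_ℙ(1), where

$$N_n(h)=n^{-1/2}\sum_ih(x_i)\,y_i/\sigma^2(x_i).$$

Every subsequence has a further subsequence along which the tests converge in law jointly with the values of N_n on an orthonormal basis. Since 𝔼N_n(h)² = ‖h‖², the joint convergence extends to each N_n(h).

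By Le Cam's third lemma, β_n converges pointwise along this subsequence to a power function of the Gaussian shift experiment. Lemma 8 proves (a).

### 5.2 Construction

**Step 1: choosing the forms.** Suppose a form P vanishes on F, and let ℓ ∈ L. Then P(· + ℓ) vanishes on the cone F, and so do its homogeneous parts. Hence $\hat F+L=\hat F$. The composition of P with the projection onto L^⊥ also vanishes on F.

It follows that $\hat F$ is the common zero set of those forms that vanish on F and are invariant under translation by L. By separability, a sequence P₁, P₂, … of such forms, with unit-norm kernels, has the same common zero set. If there are none, then $\hat F=H$, and we take p^w_n below to be an independent uniform variable.

**Step 2: a randomized switch.** Let $\hat\ell\in L$ be the least squares fit from the first n₁ = ⌊n/2⌋ observations. Let ℓ_ν be the L²(ν) projection of m_ν on L. With componentwise inequalities, define

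$$A_n=\sqrt n\,\Big\|\frac1{n_1}\sum_{i\le n_1}(y_i-\hat\ell(x_i))1\{x_i\le\cdot\}\Big\|,$$

$$a_n=\sqrt n\,\big\|\mathbb E_\nu[(m_\nu-\ell_\nu)(x)1\{x\le\cdot\}]\big\|,\qquad b_n=\sqrt n\,\|m_\nu-\ell_\nu\| .$$

Second-moment bounds give $\hat\ell-\ell_\nu=O_{\mathbb P}(n^{-1/2})$ and A_n = a_n + O_ℙ(1), uniformly on 𝒫. Also a_n ≤ Kb_n, and b_n lies between √n dist(m_ν,L) and K times that number.

Under the null, a_n ≥ cb_n for some c > 0. If not, there are unit vectors f_i ∈ F and design densities q_i with ‖∫_{x≤·} f_iq_i‖ → 0. Pass to a subsequence with f_i → f strongly and q_i → q weakly. Then ‖f‖ = 1, q ≥ 1/K and fq = 0, a contradiction.

Let κ_n → ∞ be chosen below, and let U be an independent uniform variable on [1,2]. Put p_n = p°_n if A_n > κ_nU. Otherwise put p_n = p^w_n, defined in Step 3.

The switching event differs from {a_n > κ_nU} with probability at most 𝔼 min(1, |A_n − a_n|/κ_n), which tends uniformly to zero. The latter event is independent of the data. It is possible only if b_n ≥ κ_n/K, and there p°_n is valid. Its complement is possible under the null only if b_n ≤ 2κ_n/c.

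For (i), it remains to show that p^w_n is asymptotically uniform over null laws with b_n ≤ 2κ_n/c.

**Step 3: the weakly identified branch.** Fix an integer J. Partition the cube into k congruent cubes, and let H_k ⊂ H be the corresponding step functions.

Condition on the first half of the sample. In the second half, the residuals $y_i-\hat\ell(x_i)$ have regression function g/√n, where

$$g=\sqrt n\,(m_\nu-\hat\ell),\qquad\|g\|\le b_n+O_{\mathbb P}(1).$$

Under the null, g ∈ F. Let $\bar g\in H_k$ be the cellwise ν-mean of g. Then $\|\bar g-g\|\le K\operatorname{dist}(g,H_k)$.

Form √n times the step function of cell averages of these residuals. Express it in the orthonormal basis of normalized cell indicators. For ‖g‖ ≤ J, it is asymptotically normal with mean $\bar g$ and a diagonal covariance whose entries are eventually at most 3K².

Estimate these variances consistently, truncating at 3K². Add independent Gaussian noise that raises each estimated variance to τ² = 4K². Call the result S.

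For fixed k and J, the law of S is within o(1) of $N(\bar g,\tau^2I)$ in total variation, uniformly over ν ∈ 𝒫 and ‖g‖ ≤ J. Indeed, consider any subsequence along which the variances converge. The fourth-moment bound gives a central limit theorem. The added noise then gives pointwise convergence of the centred densities, and Scheffé's lemma applies.

By Gaussian splitting, obtain from S/τ vectors S₁,…,S_J that, under the Gaussian approximation, are independent with

$$S_i\sim N(2^{-i/2}\bar g/\tau,\ I).$$

This is possible because Σ2^{-i} ≤ 1. For i ≤ J, let p^{(i)} be the p-value of Proposition 5 for S_i and the restriction of P_i to H_k. For i > J, let the p^{(i)} be independent uniform variables. Define

$$p^w_n=1-\sup_i\,(1-p^{(i)})^{2^i}.$$

Then p^w_n ≤ 2^i p^{(i)} for each i. Under the Gaussian approximation,

$$\mathbb P(1-p^w_n\le u)=\prod_i\mathbb P\big(1-p^{(i)}\le u^{2^{-i}}\big).$$

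So the Kolmogorov distance of p^w_n from uniformity is at most the sum of those of the p^{(i)}.

Choose k = k(J) ≥ J so large that the restricted kernels of P₁,…,P_J have norm at least 1/2, and

$$2\sum_{i\le J}|P_i(\bar g)|\le1/J\qquad\text{for all }\nu\in\mathcal P\text{ and all }g\in F\text{ with }\|g\|\le J .$$

This is possible because P_i(g) = 0, and compactness gives $\bar g\to g$ uniformly as k → ∞. By (4), the null Kolmogorov distance of p^w_n from uniformity is then at most 1/J plus the total variation error.

Let J = J_n → ∞ so slowly that this error tends to zero, and put κ_n = min(√J_n, log n). If b_n ≤ 2κ_n/c, then ‖g‖ ≤ J_n with probability tending uniformly to one. This proves (i).

For a fixed ν with m_ν ∉ L, a_n is a positive multiple of √n. This proves (ii).

**Step 4: power.** Under ν_{n,t} we have b_n ≤ Kt‖h‖. So the weak branch is selected with probability tending to one.

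Choose i with P_i(h) ≠ 0, and let j be its degree. For fixed t, g belongs to th + L and is bounded in probability. Hence $\bar g-g\to0$ in probability, and

$$P_i(\bar g)=t^jP_i(h)+o_{\mathbb P}(1).$$

The restriction of P_i to H_k satisfies $\|\nabla^rP_i(\bar g)\|\le j!\,\|\bar g\|^{j-r}$. As first n and then t tend to infinity, the probability that $\|\bar g\|\le(K\|h\|+1)t$ tends to one.

With probability tending to one in the same sense, the quantity δ in (5) is therefore at least c′t, where c′ > 0 does not depend on n or t. Apply (5) at level 2^{-i}α and use p^w_n ≤ 2^i p^{(i)}. This proves (iii). ∎

## 6. Three hulls

### 6.1 The logistic transition model

Hill's simulations use the regression function

$$f(x)=\zeta x+\frac{\beta x}{1+e^{-s(x-\pi)}},$$

with s > 0 known and π in a nondegenerate compact interval Π. Let F be this family on [0,1], with ζ and β real, and put v = e^{sx}. We claim that

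$$\hat F=\Big\{x\,\frac{a_0+a_1v}{b_0+b_1v}:\ (b_0,b_1)\ne(0,0)\Big\}\cap L^2[0,1]. \tag{13}$$

For f ∈ F, the functions x, xv, f and fv are linearly dependent. So for any four points,

$$\det\big[x_i,\ x_iv_i,\ f(x_i),\ f(x_i)v_i\big]_{i=1}^4=0 .$$

Each term of this determinant contains f at two different arguments. Integrating it against any bounded weight therefore gives a form of degree two that vanishes on F.

For $h\in\hat F$, the determinant thus vanishes almost everywhere. The integral of its square is 4! times the Gram determinant of x, xv, h and hv. These functions are therefore dependent, and h has the stated shape.

Conversely, let P be a form vanishing on F, and fix ζ and β. The function

$$z\mapsto P\big(\zeta x+\beta x/(v-z)\big)$$

is holomorphic on ℂ∖[1,e^s]. It vanishes at z = −e^{sπ} for π ∈ Π, so it vanishes identically. The remaining members of (13) have their pole at z = 1 or z = ∞, and are L² limits of these functions. This proves (13).

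For this model, then, one test is uniformly asymptotically exact and detects every direction outside the three-parameter family (13). That family is strictly larger than F: it contains, for instance, transitions centred outside Π. No statistic, with critical values from a bootstrap or any other method, can be asymptotically similar and have local power in those extra directions. This is a rigorous obstruction of the kind Hill suspected.

### 6.2 An analytic model with no nontrivial similar test

Choose rationally independent ω₀, ω₁, … in [0,1], and let

$$g(x,\pi)=\sum_{j\ge0}\cos(\omega_j\pi)\,x^j/j!\,.$$

A form that vanishes on g(·,π) for π in an interval does so for all real π, by analyticity. By Kronecker's theorem, the hull then contains Σ s_jx^j/j! for every sequence with |s_j| ≤ 1. Since the hull is a closed cone, it is all of L²[0,1]. By Theorem 4(a), every asymptotically similar test has local power α in every direction.

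### 6.3 Weakly identified nonlinear GMM

In the limit experiment of Andrews and Mikusheva (2016a, 2022), one observes a vector-valued Gaussian process G(ϑ). Its covariance is known, and its mean m is an unknown element of its separable reproducing kernel Hilbert space H.

Consider the null that m(ϑ) = 0 for some ϑ ∈ Θ₀. Taking Θ₀ to be the whole parameter space gives the overidentification test. Taking a slice gives a subvector test.

**Corollary 9.** Suppose that for every N there are ϑ₁,…,ϑ_N ∈ Θ₀ such that (G(ϑ₁),…,G(ϑ_N)) has nonsingular covariance. Then every similar test has power α at every m ∈ H.

**Proof.** The null set F is a cone. Let P be a form of degree j that vanishes on F. Take m ∈ H and N = j + 1.

By nonsingularity, evaluation at ϑ₁,…,ϑ_N maps H onto the full Euclidean space. Choose h_i ∈ H with h_i(ϑ_i) = −m(ϑ_i) and h_i(ϑ_l) = 0 for l ≠ i. Then m + Σ_{i∈S}h_i ∈ F for every nonempty S ⊂ {1,…,N}.

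The N-th finite difference of P is zero:

$$\sum_{S\subset\{1,\dots,N\}}(-1)^{|S|}P\Big(m+\sum_{i\in S}h_i\Big)=0 .$$

Every term with S nonempty vanishes, so P(m) = 0. Thus $\hat F=H$, and Lemma 8 applies. ∎

The hypothesis fails for finitely many linear moments, which is the setting of Corollary 3.

## 7. Scope

These results concern existence and rates. The constants in the exponents of (2) and (3) do not match, and I have not optimized them or studied finite-sample power numerically. Like other similar tests at singular points, these tests may reject at observations close to the null set (see Perlman and Wu 1999).

Theorem 2 allows any dependence that satisfies its uniform normal approximation. Theorem 4 is proved for independent observations with bounded regressors, so it covers Hill's regression functions but not his autoregressive sampling scheme.
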